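\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tO}{\widetilde O}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\bO}{\boldsymbol\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
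\newtheorem{remark}[theorem]{Remark}

\title{Modulational Instability of Thin Helical Vortices\\ in the Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A thin helical vortex is a periodic traveling wave of the three-dimensional Euler equations and the basic model of a rotor wake. Following Levy and Forsdyke, Betchov and Widnall, it has long been expected to be unstable. That expectation rests on filament models, which replace the vortex core by a regularization of the Biot--Savart law. We prove the instability for the Euler equations themselves, for every pitch and every smooth, compactly supported, monotone core profile with a nondegenerate maximum. The unstable eigenvalues obey the dispersion relation of the filament model, including its nonlocal and core-dependent terms, uniformly as the wave number tends to zero. This yields the side-band instability predicted by Whitham theory, Widnall's pairing instability at small pitch, and nonlinear orbital instability.
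\end{abstract}

\section{Introduction}

We study the stability of helical vortices in an ideal fluid, whose velocity obeys the Euler equations
\begin{equation}\label{euler}
\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla p=0,\qquad \dv\mathbf u=0,\qquad x\in\R^3 .
\end{equation}
A helical vortex is a solution whose vorticity is confined to a thin tube around a helix, and which moves along the axis of the helix without changing shape. It is therefore a periodic traveling wave. Such vortices trail from the blade tips of propellers, helicopter rotors and wind turbines. In experiments their coils bunch together, pair and finally break down: see \cite{QBL} and its references.

The theory of this process goes back to Levy and Forsdyke \cite{LF}. Using the local induction approximation, Betchov \cite{Be} found that a helix is unstable to all disturbances whose wave number along the curve is smaller than its curvature. Widnall \cite{Wi} kept the whole Biot--Savart integral, with a cut-off at the scale of the core. Besides the long-wave mode, she found a mutual-inductance, or pairing, mode of tightly wound helices. These works replace \eqref{euler} by an evolution equation for a curve, a step supported by formal asymptotics \cite{MS,Sa}.

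Rigorous work on thin helical vortices has concentrated on flows that keep the helical symmetry. Exact solutions were constructed by D\'avila, del Pino, Musso and Wei \cite{DDMW}; see \cite{CW,AMY} for compactly supported cross-sections. The predicted instabilities break this symmetry. For straight vortex columns, where the spectral problem reduces to an ODE, there are the stability results of Gallay and Smets \cite{GS} and the instability results of Albritton and O\.za\'nski \cite{AO}. The local criterion of \cite{FV} applies to general flows, but it concerns arbitrarily short waves and produces no eigenfunction. To our knowledge, neither Betchov's nor Widnall's instability has been proved for a solution of \eqref{euler}.

Our aim is to prove both. The main result, Theorem \ref{T:main}, produces eigenvalues of the linearized Euler equations that agree with those of the filament model up to a relative error which is a power of the core size. To describe one consequence, let the core have radius one and circulation $\Gamma$, and let the helix have radius $R\gg1$ and pitch $2\pi hR$. Then disturbances with $\beta$ waves per turn have an eigenvalue
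\[
\lambda=\frac{\Gamma\log R}{4\pi R^2(1+h^2)^{3/2}}\;\beta\left(\sqrt{1-(1+h^2)\beta^2}-ih+o(1)\right),
\]
uniformly for $0<\beta\le\beta_0<(1+h^2)^{-1/2}$. In particular, each sufficiently thin helix has unstable spectrum accumulating at the origin.

We follow the strategy used by Johnson and Perkins \cite{JP} for the conduit equation, which builds on \cite{Se,BNR}. Variations along the family of traveling waves generate a Jordan block at the origin. One projects the Bloch operators onto these variations, rescales the phase by the Bloch frequency, and identifies the resulting matrix with that of the formal theory. For \eqref{euler} the zero eigenvalue has infinite multiplicity, since every vortex surface carries its own conserved quantities, so the spectral projections of \cite{JP} are not available. We replace them by a coercivity estimate for the internal modes of the core. We also use Arnold's isovortical variations \cite{Ar} and, as in Lin's work on planar flows \cite{Li}, integration along particle paths.

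Section \ref{S:basic} constructs the vortices. Section \ref{S:formal} recalls the filament and modulation equations and states the main theorem. In Section \ref{S:rigorous} we reduce the spectral problem to a $2\times2$ matrix, which Section \ref{S:proof} compares with that of the filament model. Section \ref{S:regimes} treats fixed and small pitch and deduces nonlinear instability.

\section{Basic Properties of Helical Flows}\label{S:basic}

\subsection{Screw Symmetry \& Tubular Coordinates}

Fix $h_0>0$. Throughout, $R$ is large and
\[
R^{-\alpha}\le h\le h_0,
\]
where $\alpha>0$ is a small absolute constant. We write $A\lesssim B$, or $A=\tO(B)$, if $|A|\le CR^{p\alpha}B$ with $p$ an absolute constant and $C$ depending only on $h_0$, $\alpha$ and the core profile. Thus powers of $h^{-1}$ and of $\log R$ are $\tO(1)$. Finitely many exponents $p$ occur, and $\alpha$ is chosen so that $p\alpha\le1/10$ for all of them. The symbols $C$ and $O(\cdot)$ carry no such loss. Set
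\[
\eps=\frac1{R\sqrt{1+h^2}},\qquad Z=\eps(-x_2,x_1,hR),\qquad \gamma(s)=R(\cos\eps s,\sin\eps s,h\eps s).
\]
The field $Z$ generates screw motions, and $\gamma$ is a unit speed orbit with curvature $\kappa=\eps(1+h^2)^{-1/2}$. Let $(\bt,\bn,\bb)$ be its Frenet frame and let $e_r=-\bn$. In the coordinates
\[
X(y,s)=\gamma(s)+y_1\bn(s)+y_2\bb(s)
\]
we have $Z=\partial_s$ and $dx=(1-\kappa y_1)\,dy\,ds$. We identify $y\in\R^2$ with $y_1\bn+y_2\bb$, and write $D_\varrho=\{|y|\le\varrho\}$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

For $y,y'$ in a fixed disc put $\eta=y'-y$ and $\bd=X(y',s+\sigma)-X(y,s)$. Taylor's formula gives
\begin{equation}\label{taylor}
\bd=\eta+\sigma\bt(s)+O\big(\eps|\sigma|(1+|\sigma|)\big),\qquad Z(X(y',s+\sigma))=\bt(s)+O\big(\eps(1+|\sigma|)\big).
\end{equation}
Using this for $|\sigma|\le c_1/\eps$, with $c_1$ small, and the third component of $\bd$ otherwise, we get
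\begin{equation}\label{chord}
|\eta|+|\sigma|\lesssim|\bd|\qquad\text{for all }\sigma\in\R .
\end{equation}
In particular, tubes of any fixed radius are embedded when $R$ is large.

Let $G=(4\pi|x|)^{-1}$ and let $\BS[f]=\int\nabla G(\cdot-x')\times f(x')\,dx'$. We consider vorticity fields $\bO=\Omega(y)Z$. They are divergence free, and their flux density through $\{s=0\}$ is $\varpi=(1-\kappa y_1)\Omega$. Fix a large integer $n_0$, and let $\Delta^{-1}$ denote convolution with $\frac1{2\pi}\log|y|$.

\begin{lemma}\label{L:BS}
If $\Omega$ is supported in $D_2$, then $\BS[\Omega Z](X(\cdot,0))=\nabla^\perp\Delta^{-1}\Omega+\tO(\eps)\|\Omega\|_{C^{n_0}}$ in $C^{n_0}(D_3)$.
\end{lemma}

\begin{proof}
The left side is $\frac1{4\pi}\iint|\bd|^{-3}\,\bd\times Z(X(y',\sigma))\,\varpi(y')\,d\sigma\,dy'$. Replacing $\bd$, $Z$, $\varpi$ by $\eta+\sigma\bt$, $\bt$, $\Omega$ gives the planar Biot--Savart law. The region $|\sigma|\ge c_1/\eps$ contributes $\tO(\eps)$ to each integral, by \eqref{chord}. Elsewhere the kernels differ by $O(\eps(1+|\sigma|))(|\eta|+|\sigma|)^{-2}$, whose integral is $O(\eps\log R)$. To estimate derivatives, take $\eta$ as the variable of integration. Then $\bd$ and $Z$ are affine in $y$, with gradients $O(\eps|\sigma|)$ and $O(\eps)$, so each derivative falling on the kernel gains a factor $\tO(\eps)$.
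\end{proof}

\subsection{Existence of Traveling Helical Vortices}

Let $(I,\theta)$ be polar coordinates with $I=|y|^2/2$. Let $\Pi$ denote the average in $\theta$, and $\Pi^\perp=1-\Pi$. A \emph{core profile} is a smooth nonincreasing function $\Omega_*(I)$ which vanishes for $|y|\ge1$ and satisfies $\Omega_*'(0)<0$. Its circulation is $\Gamma_*=\int\Omega_*\,dy$, its stream function is $\Psi_*=\Delta^{-1}\Omega_*$, and its angular velocity satisfies
\[
\nu_*(I)=\partial_I\Psi_*=\tfrac12\int_0^1\Omega_*(tI)\,dt>0,\qquad \nu_*'(I)<0 .
\]
Hence $\Omega_*=g(\Psi_*)$ for a smooth $g\geq 0$, and $g'(\Psi_*)=\Omega_*'/\nu_*$. With $\varrho=|y|$, the function $\mathsf v=\partial_\varrho\Psi_*$ is a positive solution of $\mathsf v''+\mathsf v'/\varrho-\mathsf v/\varrho^2=g'(\Psi_*)\mathsf v$. For $\phi=\sum\phi_m(\varrho)e^{im\theta}$ with $\nabla\phi\in L^2(\R^2)$, integration by parts and density therefore give
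\begin{equation}\label{aform}
\begin{aligned}
\mathfrak a(\phi)&:=\int|\nabla\phi|^2+\frac{\Omega_*'}{\nu_*}|\Pi^\perp\phi|^2\,dy\\
&=\int|\nabla\Pi\phi|^2dy+2\pi\sum_{m\ne0}\int_0^\infty\Big(\mathsf v^2\big|(\phi_m/\mathsf v)'\big|^2+\frac{m^2-1}{\varrho^2}|\phi_m|^2\Big)\varrho\,d\varrho .
\end{aligned}
\end{equation}
So $\mathfrak a\ge0$, with equality only on the span of $1$, $\partial_1\Psi_*$, $\partial_2\Psi_*$.

Solutions like the following are known \cite{DDMW,CW,AMY}. We include a construction because we need a general profile and specific estimates.

\begin{proposition}\label{P:exist}
There is a smooth steady solution $U=\BS[\Omega Z]-ce_3$ of \eqref{euler}, with $\Omega$ supported in $D_{3/2}$, such that $U\times Z=\nabla\Psi$ and $\Omega=g(\Psi)$ on $D_3$, and
\begin{equation}\label{base}
\int y\,\varpi\,dy=0,\qquad \|\Psi-\Psi_*\|_{C^{n_0}(D_3)}+|c|\lesssim\eps .
\end{equation}
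\end{proposition}

\begin{proof}
For any $\Omega$, the field $\BS[\Omega Z]$ is divergence free and commutes with $Z$. Hence $\BS[\Omega Z]\times Z$ is the gradient of a $Z$-invariant function $\psi[\Omega]$, which we normalize to equal $\Delta^{-1}\Omega$ at $y=0$. By Lemma \ref{L:BS}, $\psi[\cdot]-\Delta^{-1}$ has norm $\tO(\eps)$ on $C^{n_0}$. Rotation by $\pi$ about the $x_1$-axis shows that $\psi[\cdot]$ preserves evenness in $y_2$. Also $-e_3\times Z=\nabla\psi_1$, where $\psi_1=\frac\eps2(x_1^2+x_2^2-R^2)=-(1+h^2)^{-1/2}y_1+O(\eps)$. We solve
\[
\Psi=\psi[g(\Psi)]+c\psi_1+c',\qquad \Psi(0)=\Psi_*(0),\qquad \int y_1(1-\kappa y_1)g(\Psi)\,dy=0
\]
for $c,c'\in\R$ and $\Psi\in C^{n_0}(D_3)$ even in $y_2$.

Without the $\tO(\eps)$ terms, $(\Psi_*,0,0)$ is a solution, and the linearization there is a compact perturbation of the identity. An element of its kernel satisfies
\[
\phi=\Delta^{-1}(g'(\Psi_*)\phi)-c(1+h^2)^{-1/2}y_1+c',\qquad\phi(0)=0,\qquad\int y_1g'(\Psi_*)\phi\,dy=0 .
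\]
The radial part of $\phi$ is a regular solution of a homogeneous radial ODE and vanishes at the origin, so it is zero. The first harmonic is a multiple of $\partial_1\Psi_*$, and vanishes by the last condition. The higher harmonics extend to decaying solutions on $\R^2$, and vanish by \eqref{aform}. Then $c=c'=0$.

The contraction principle now gives a solution satisfying \eqref{base}, which is smooth by elliptic regularity. Finally $U\times\bO$ equals $g(\Psi)\nabla\Psi$ in the tube and zero outside. It is a gradient, so $U$ is steady.
\end{proof}

From now on $U$ is this solution, and $\Gamma=\int\varpi\,dy=\Gamma_*+\tO(\eps)$. In the tube we write $U=U^1\bn+U^2\bb+U^sZ$. Then $(1-\kappa y_1)(U^1,U^2)=\nabla^\perp\Psi$, which gives
\begin{equation}\label{moments}
\int\varpi U^1dy=\int\varpi U^2dy=0,\qquad \int\varpi\,y_1U^2dy=\int\Omega_*\nu_*y_1^2\,dy+\tO(\eps)=\frac{\Gamma_*^2}{8\pi}+\tO(\eps).
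\end{equation}

\begin{lemma}\label{L:coord}
There is a smooth change of the variable $y$, $\tO(\eps)$-close to the identity in $C^4$, and a coordinate $\tilde s=s-j(y)$ with $\|j\|_{C^1}\lesssim\eps$, with the following properties. Denote the new polar coordinates again by $(I,\theta)$. On the tube $\cT=\{I\le2\}$,
\[
dx=dI\,d\theta\,d\tilde s,\qquad Z=\partial_{\tilde s},\qquad \Omega=\Omega(I),\qquad U=\nu(I)\partial_\theta+w(I)\partial_{\tilde s}.
\]
Moreover $(\Omega,\nu)=(\Omega_*,\nu_*)+\tO(\eps)$ in $C^1$, and
\begin{equation}\label{w}
w=\tO(\eps),\qquad |w(I)-w(0)|\le C\eps\sqrt I .
\end{equation}
\end{lemma}

\begin{proof}
The change of $y$ is the isochore Morse lemma \cite{CV}, and we recall the construction. After a translation and the addition of a constant, both $\tO(\eps)$, the function $\Psi-\Psi_*$ vanishes to second order at $0$. Let $\Psi_t=\Psi_*+t(\Psi-\Psi_*)$. Hadamard's lemma near $0$, and division by $|\nabla\Psi_t|^2$ elsewhere, give smooth fields $Y_t=\tO(\eps)$ with $Y_t\cdot\nabla\Psi_t=\Psi_*-\Psi$. Their flow makes $\Psi$ radial.

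The form $(1-\kappa y_1)dy$ then reads $f\,dI\,d\theta$ with $f=1+\tO(\eps)$. We replace $I$ by $\int_0^I\Pi f$ and $\theta$ by $\theta+\partial_\theta^{-1}(f/\Pi f-1)$. This change is smooth at the origin, because $\Pi$ and $\partial_\theta^{-1}$ are weighted averages of rotations. Each step loses a bounded number of derivatives.

The transverse flow is now $\nu\partial_\theta$ with $\nu=\partial_I\Psi$. Put $w=\Pi U^s$ and $j=(\nu\partial_\theta)^{-1}\Pi^\perp U^s$. Lemma \ref{L:BS} gives $U^s=\tO(\eps)$. For the second bound in \eqref{w}, note that $U\cdot Z$ is constant, since $U$ commutes with $Z$ and $\curl U$ is parallel to $Z$. Also $U^s-U\cdot Z=U\cdot(\nabla s-Z)=O(\eps)$ in $C^1$.
\end{proof}

\section{The Filament and Modulation Equations}\label{S:formal}

Let $G_\mu=\frac1{4\pi}(|x|^2+\mu^2)^{-1/2}$. In the model of Rosenhead and Moore \cite{Mo,Sa}, the center line $\Xi$ of a thin vortex moves by
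\begin{equation}\label{RM}
\partial_t\Xi(s)=\Gamma\int\nabla G_\mu\big(\Xi(s)-\Xi(s')\big)\times\partial_s\Xi(s')\,ds' .
\end{equation}
For thin cores this is asymptotically equivalent to the cut-off model of \cite{Wi}. We take
\begin{equation}\label{mu}
\log\mu=\frac1{\Gamma_*^2}\iint\Omega_*(y)\Omega_*(y')\log|y-y'|\,dy\,dy'-\frac12 .
\end{equation}
For a uniform core of radius one, this formula gives Moore's value $\mu=e^{-3/4}$.

We first recall the formal prediction for slow modulations, which is not used in the proofs. Describe the curve by its polar angle $\varphi$, its radius $\sqrt{2\rho(\varphi,t)}$, and its local pitch $\mathsf p=\partial_\varphi x_3$. Equation \eqref{RM} is Hamiltonian with $\rho$ conjugate to $x_3$. To leading order in $\log R$ the energy of a helix is proportional to its length. The Whitham modulation system is therefore
\[
\Gamma\partial_t\mathsf p=\partial_\varphi\mathsf e_\rho,\qquad\Gamma\partial_t\rho=\partial_\varphi\mathsf e_{\mathsf p},\qquad \mathsf e(\mathsf p,\rho)\approx\frac{\Gamma^2\log R}{4\pi}\sqrt{2\rho+\mathsf p^2}.
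\]
It is elliptic, since $\mathsf e_{\rho\rho}<0<\mathsf e_{\mathsf{pp}}$. Its linearization has solutions $e^{\lambda t+i\beta\varphi}$ with
\begin{equation}\label{whitham}
\lambda=\frac{\Gamma\log R}{4\pi R^2(1+h^2)^{3/2}}\,\beta\,(\pm1-ih).
\end{equation}

We next linearize \eqref{RM} exactly. On $\gamma$ its right side has the form $c_fe_3+w_f\bt$. A displacement $V(s)$ changes the vorticity $\Gamma\bt\,\delta_\gamma$ by $\Gamma\curl(V\times\bt\,\delta_\gamma)$, and a constant displacement does not change the velocity of the curve. With $E_\mu=\nabla^2G_\mu-(\Delta G_\mu)\mathrm{Id}$, the linearization in the moving frame is thus $\partial_tV=\cA_fV$, where
\begin{equation}\label{Af}
\cA_fV(s)=\Gamma\int E_\mu\big(\gamma(s+\sigma)-\gamma(s)\big)\big[(V(s+\sigma)-V(s))\times\bt(s+\sigma)\big]d\sigma-w_fV'(s).
\end{equation}
For $0<\beta\le R^\alpha$ and $a\in\mathbb C^2$ put
\[
k=\eps\beta,\qquad V_a(s)=e^{iks}\big(a_1e_3+a_2e_r(s)\big),\qquad [a]=k|a_1|+\eps|a_2| .
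\]
The two components of $a$ modulate the phase and the radius of the helix. Note that
\begin{equation}\label{V}
k|V_a|+|V_a'|\lesssim[a],\qquad|V_a''|\lesssim\eps[a].
\end{equation}
Tangential displacements are reparametrizations, so we define a matrix $M$ by $\cA_fV_a=V_{Ma}$ modulo $\bt$. To compute it, let
\[
\vt=\eps\sigma,\quad\sC=\cos\vt,\quad\sS=\sin\vt,\quad q=2(1-\sC)+h^2\vt^2+(\mu/R)^2,\quad\hat q=q-3(\mu/R)^2 .
\]
At $s=0$ the chord in \eqref{Af} is $R\,\mathsf d$ with $\mathsf d=(\sC-1,\sS,h\vt)$, and
\[
E_\mu=\frac{3\,\mathsf d\otimes\mathsf d-\hat q\,\mathrm{Id}}{4\pi R^3q^{5/2}},\qquad\bt\,d\sigma=R(-\sS,\sC,h)\,d\vt,\qquad \eps w_f=\frac{\Gamma hJ}{4\pi R^2},\quad J=\int_\R\frac{1-\sC-\vt\sS}{q^{3/2}}d\vt .
\]
The coefficients of $e_3$ and $e_r$ are the scalar products with $(0,-h,1)$ and $(1,0,0)$. We find
\begin{equation}\label{M}
M=-\frac\Gamma{4\pi R^2}\begin{pmatrix}iW&Q\\P&iW\end{pmatrix},
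\end{equation}
where
\begin{align*}
P&=\int_\R(1-\cos\beta\vt)\,\frac{3(1-\sC)^2+\hat q\,\sC}{q^{5/2}}\,d\vt,\\
Q&=-\int_\R\frac{3h^2(\vt-\sS)\big[(\vt-\sS)\cos\beta\vt+\sS-\vt\sC\big]+\hat q\,\big[h^2+\sC-(1+h^2\sC)\cos\beta\vt\big]}{q^{5/2}}\,d\vt-h^2J,\\
W&=h\int_\R\sin\beta\vt\,\frac{3(\vt-\sS)(1-\sC)+\hat q\,\sS}{q^{5/2}}\,d\vt+\beta hJ .
\end{align*}
The filament is unstable exactly when $PQ>0$. We will use the bounds
\begin{equation}\label{PQW}
P=\tO(\beta^2),\qquad Q=\tO(1),\qquad W=\tO(\beta).
\end{equation}
They follow from $1-\cos\beta\vt\le\beta^2\vt^2$, $|\sin\beta\vt|\le\beta|\vt|$ and $q\ge h^2\vt^2+(\mu/R)^2$. The only exception is the tail of $\int(1-\cos\beta\vt)\,q^{-3/2}\sC\,d\vt$, where one first integrates the factor $\sC$ by parts.

We now return to the fluid. A vector field $v$ is a \emph{Bloch field with $\beta$ waves per turn} if $[Z,v]=ikv$, where $[\cdot,\cdot]$ is the Lie bracket. Its modulus is then invariant under screw motions. We call $\lambda$ an \emph{eigenvalue at $\beta$} if
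\begin{equation}\label{lin}
\lambda v+U\cdot\nabla v+v\cdot\nabla U+\nabla p=0,\qquad\dv v=0
\end{equation}
has a smooth Bloch solution $v\ne0$ with finite energy per unit length and with $\curl v$ supported in $\cT$.

\begin{theorem}\label{T:main}
There is $\alpha>0$ such that, for every core profile and every $h_0>0$, there are constants $R_0$ and $C_0$ with the following property. Suppose that
\[
R\ge R_0,\qquad R^{-\alpha}\le h\le h_0,\qquad0<\beta\le R^\alpha,\qquad PQ\ge C_0\beta^2 .
\]
Then the vortex $U$ of Proposition \ref{P:exist} has an eigenvalue $\lambda$ at $\beta$ with $\re\lambda>0$ and
\[
\Big|\lambda-\frac\Gamma{4\pi R^2}\big(\sqrt{PQ}-iW\big)\Big|\le\frac{\Gamma\beta}{4\pi R^2}\,R^{-1/3}.
\]
\end{theorem}

The threshold $C_0$ is mild. At fixed pitch $PQ/\beta^2$ is of order $(\log R)^2$ inside the unstable band, and in the pairing regime it is of order $h^{-4}$.

\section{Rigorous Modulational Stability Theory}\label{S:rigorous}

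\subsection{Linearization \& Set Up}

For Bloch fields let $\langle u,v\rangle=\int u\cdot\bar v\,dx$, the integral being over the slab $0<x_3<h(1+h^2)^{-1/2}$. This slab is a fundamental domain for the time-one flow of $Z$. Let $\cV$ be the Hilbert space of divergence free Bloch fields with $\|u\|^2=\langle u,u\rangle<\infty$.

For $f$ supported in $\cT$, put $\PP f=f+\nabla\pi_f$ with $\pi_f=\sum_j\partial_jG*f_j$. The functions $\pi_f$ and $\nabla\pi_f$ decay like the inverse first and second powers of the distance to the axis. Hence, on Bloch fields, $\PP$ is the orthogonal projection onto $\cV$.

On $\cT$ we write Bloch fields as $\xi=e^{ik\tilde s}(\xi^I\partial_I+\xi^\theta\partial_\theta+\xi^{\tilde s}\partial_{\tilde s})$, and $\Pi$ acts on these components. The \emph{transverse part} $\xi_\perp=(\xi^I,\xi^\theta)$ is the class of $\xi$ modulo $Z$. We regard it as a vector field on the disc $\{I\le2\}$, with its $L^2$ norm. The skew-Hermitian form
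\begin{equation}\label{omega}
\omega(\xi,v)=-\langle\xi\times\bO,v\rangle=\int\varpi\,Z\cdot(\xi\times\bar v)\,dy=\iint\Omega\,\big(\xi^I\overline{v^\theta}-\xi^\theta\overline{v^I}\big)\,dI\,d\theta
\end{equation}
depends only on transverse parts. The operator $\cL=[U,\cdot\,]$ also acts on transverse parts. With $\Lambda(I)=\lambda+ikw(I)$, the equation $(\lambda+\cL)\xi=u$ modulo $Z$ reads
\begin{equation}\label{transport}
(\Lambda+\nu\partial_\theta)\xi^I=u^I,\qquad(\Lambda+\nu\partial_\theta)\xi^\theta-\nu'\xi^I=u^\theta .
\end{equation}
For $\re\lambda>0$, Fourier series in $\theta$ give a bounded inverse $(\lambda+\cL)^{-1}$ on transverse fields. It acts on each circle separately and commutes with $\Pi$. It is also clear from \eqref{transport} that $\omega(\cL\xi,\xi')=-\omega(\xi,\cL\xi')$. Consequently, if
\[
\cA\xi=\PP(\xi\times\bO)-\cL\xi,
\]
then $\omega(\cA\xi,\xi')=\langle\PP(\xi\times\bO),\PP(\xi'\times\bO)\rangle-\omega(\cL\xi,\xi')$ is a Hermitian form.

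\begin{lemma}\label{L:mode}
Let $\re\lambda>0$ and $\xi_\perp\in L^2$. If $v=\PP(\xi\times\bO)$ is nonzero and $(\lambda+\cL)\xi=v$ modulo $Z$ on $\cT$, then $\lambda$ is an eigenvalue at $\beta$.
\end{lemma}

\begin{proof}
Regard $f=\xi\times\bO$ as a one-form. The flow of $U$ preserves $\bO$ and volume, so $\lambda f+U\cdot\nabla f+\sum_jf_j\nabla U_j=v\times\bO$. The operator on the left maps gradients to gradients, and $v\cdot\nabla U=\sum_jv_j\nabla U_j-v\times\bO$. Hence $v$ solves \eqref{lin} in distributions. Its vorticity $\curl f$ is supported in $\cT$ and satisfies
\begin{equation}\label{vort}
(\lambda+\cL)\curl v=ik\Omega v-(v\cdot\nabla\Omega)Z .
\end{equation}
By Lemma \ref{L:coord}, transport by $U$ in $\cT$ grows at most polynomially in time in each Sobolev norm, of positive or negative order. So $\curl v$ is as regular as $v$, and $v$ is smooth by induction.
\end{proof}

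\subsection{Analysis of the Core Modes}

Extend $V_a$ to $\cT$ as a function of $s$ alone. By \eqref{base} we have $\int\varpi Z\,dy=\Gamma\bt$, so
\begin{equation}\label{omegaV}
\omega(V_a,V_{a'})=\Gamma(1+h^2)^{-1/2}\big(a_1\overline{a_2'}-a_2\overline{a_1'}\big).
\end{equation}
Define $\cV_0=\{u\in\cV:\omega(V_a,u)=0\text{ for all }a\}$. By \eqref{omega}, this is the orthogonal complement of the fields $\PP(V_a\times\bO)$. Let $\cL_0$ be the operator in \eqref{transport} with $\Lambda=0$. It has a uniformly bounded inverse on the range of $\Pi^\perp$, and $\omega(\cL_0^{-1}\Pi^\perp u,u)$ is real.

\begin{lemma}\label{L:coercive}
There is $c_0>0$ such that, for large $R$, uniformly in $h$ and $\beta$,
\[
\|u\|^2+\omega(\cL_0^{-1}\Pi^\perp u,u)\ge c_0\|u\|^2\qquad\text{for all }u\in\cV_0 .
\]
\end{lemma}

\begin{proof}
Otherwise there are $R_n\to\infty$ and $u_n\in\cV_0$ with $\|u_n\|=1$ and $\limsup\omega(\cL_0^{-1}\Pi^\perp u_n,u_n)\le-1$. Pass to a subsequence along which the $y$-components of $u_n$ at $s=0$ converge weakly in $L^2_{\rm loc}(\R^2)$. Since $k\to0$, the limit is divergence free. It is therefore $\nabla^\perp\phi$ with $\int|\nabla\phi|^2\le1$.

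In the coordinates of Lemma \ref{L:coord}, $(u_n)_\perp$ has the same weak limit, and its divergence $-iku_n^{\tilde s}$ tends to zero in $L^2$. Thus $(u_n)_\perp=\nabla^\perp\phi_n+o(1)$ in $L^2$ of the disc, where $\phi_n\to\phi$ weakly in $H^1$ and strongly in $L^2$. We have $\cL_0^{-1}\Pi^\perp\nabla^\perp\phi_n=\nabla^\perp(\nu\partial_\theta)^{-1}\Pi^\perp\phi_n$, so integration by parts gives
\[
\omega(\cL_0^{-1}\Pi^\perp u_n,u_n)=\iint\frac{\Omega'}\nu|\Pi^\perp\phi_n|^2\,dI\,d\theta+o(1)\longrightarrow\int\frac{\Omega_*'}{\nu_*}|\Pi^\perp\phi|^2dy .
\]
Hence $\nabla\phi\ne0$ and $\mathfrak a(\phi)\le0$. By \eqref{aform}, $\phi=b\cdot\nabla\Psi_*$ up to a constant, with $b\ne0$. On the other hand, the condition $u_n\in\cV_0$ becomes in the limit
\[
0=\int\Omega_*\nabla^\perp\phi\,dy=\tfrac12(-b_2,b_1)\int\Omega_*^2\,dy,
\]
which is a contradiction.
\end{proof}

On the range of $\Pi$, the operator $(\lambda+\cL)^{-1}$ is as large as $|\Lambda|^{-2}$. This reflects the infinitely many zero modes of the core. We control it by a sign, which comes from $\nu'<0$. For a large constant $C_1$ we restrict $\lambda$ to a region
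\begin{equation}\label{region}
\re\lambda\ge C_1\eps k,\qquad|\lambda|\lesssim\eps k,
\end{equation}
and we set $\mathcal B_\lambda(u,v)=\langle u,v\rangle+\omega((\lambda+\cL)^{-1}u,v)$.

\begin{lemma}\label{L:resolvent}
If $C_1$ is large and \eqref{region} holds, then $\|u\|^2\lesssim|\mathcal B_\lambda(u,u)|$ for all $u\in\cV_0$.
\end{lemma}

\begin{proof}
Write $\Lambda=\lambda_1+i\varsigma$, with $\lambda_1=\lambda+ikw(0)$ and $\varsigma=k(w-w(0))$. By \eqref{w} and \eqref{region}, $|\lambda_1|\lesssim\re\lambda$ and $\Lambda=\tO(\eps^2)$. On the range of $\Pi^\perp$ we therefore have $(\lambda+\cL)^{-1}=\cL_0^{-1}+\tO(\eps^2)$.

Let $\xi=(\lambda+\cL)^{-1}\Pi u$. By \eqref{omega} and \eqref{transport},
\[
\omega(\xi,u)=\iint\Omega\Big(2i\bar\Lambda\im\big(\xi^I\overline{\xi^\theta}\big)-\nu'|\xi^I|^2\Big)dI\,d\theta .
\]
Since $\re(i\lambda_1\bar\Lambda)=\varsigma\re\lambda$, it follows that
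\[
\re\big(\lambda_1\omega(\xi,u)\big)=\re\lambda\iint\Omega\Big(2\varsigma\im\big(\xi^I\overline{\xi^\theta}\big)-\nu'|\xi^I|^2\Big)dI\,d\theta .
\]
By \eqref{w} and \eqref{transport}, $|\varsigma\xi^\theta|\le CC_1^{-1}\big(\sqrt I\,|\Pi u^\theta|+|\xi^I|\big)$, and the $L^2$ norm of $\sqrt I\,\Pi u^\theta$ is at most $C\|u\|$. As $\Omega\geq0$ and $-\nu'$ is bounded below by a positive constant, the last integral is at least $-\frac14c_0\|u\|^2$ when $C_1$ is large. Lemma \ref{L:coercive} now gives
\[
\re\big(\lambda_1\mathcal B_\lambda(u,u)\big)\ge\tfrac12c_0\re\lambda\,\|u\|^2 .\qedhere
\]
\end{proof}

\subsection{Modulational Stability Calculation}

We next show that the fields $V_a$ are approximate eigenfunctions, and that they force the singular modes only weakly.

\begin{lemma}\label{L:residual}
Let $|\lambda|\lesssim\eps k$ and $r=(\cA-\lambda)V_a$. There is $r^\sharp\in\cV_0$ such that $\Pi(r-r^\sharp)_\perp=0$ on the support of $\Omega$, and
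\[
\|r_\perp\|+\|r^\sharp\|\lesssim\eps[a].
\]
\end{lemma}

\begin{proof}
Write $V=V_a$. For a constant vector $b$, translation invariance gives $\PP(b\times\bO)+b\cdot\nabla U=0$. Take $b=V(0)$ and evaluate at $X(y,0)$. This yields the exact formula
\[
\cA V=\iint\nabla^2G(\bd)\big[(V(\sigma)-V(0))\times Z(X(y',\sigma))\big]\varpi(y')\,d\sigma\,dy'-U^sV'(0).
\]
The last term is $\tO(\eps[a])$, and so is $\lambda V$. By \eqref{chord} and \eqref{V}, the integrand is $\tO([a])(|\eta|+|\sigma|)^{-2}$. As in Lemma \ref{L:BS}, we may replace it by $\sigma\nabla^2G(\eta+\sigma\bt)\,b'\,\Omega_*(y')$, where $b'=V'(0)\times\bt$, at the cost of an error $\tO(\eps[a])$. The components normal to $\bt$ are then odd in $\sigma$, and
\[
\int_\R\sigma\,\nabla^2G(\eta+\sigma\bt)\,b'\,d\sigma=\frac{\eta\cdot b'}{2\pi|\eta|^2}\,\bt .
\]
Hence $r=-(b'\cdot\nabla\Psi_*)Z+\tO(\eps[a])$ uniformly on the cross-section. As $\nabla\Psi_*$ is odd in $y$, both $r_\perp$ and $\Pi r^{\tilde s}$ are $\tO(\eps[a])$.

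Next, $\dv r=-(\lambda+U\cdot\nabla)\dv V$, and $\dv V=\nabla s\cdot V'=\tO([a])$. Averaging in $\theta$, we find
\[
\partial_I\Pi r^I=-ik\,\Pi r^{\tilde s}-\Lambda\,\Pi\big(e^{-ik\tilde s}\dv V\big)=\tO(k\eps[a]).
\]
The same bound holds for $\Pi r^I$, which vanishes at $I=0$. Choose a cut-off $\zeta(I)$ equal to one on the support of $\Omega$ and to zero near $I=2$. The field
\[
e^{ik\tilde s}\Big(\zeta\Pi r^I\,\partial_I+\zeta\Pi r^\theta\,\partial_\theta+\frac ik\,\partial_I(\zeta\Pi r^I)\,\partial_{\tilde s}\Big)
\]
is divergence free and has norm $\tO(\eps[a])$.

To place it in $\cV_0$, subtract a combination of the two fields $e^{ik\tilde s}\nabla^\perp(\zeta\sqrt I\,e^{\pm i\theta})$. These are divergence free and are annihilated by $\Pi$. On the support of $\Omega$ their transverse parts are independent constant vectors, so their pairing with the $V_a$ under $\omega$ is uniformly nondegenerate. The result is $r^\sharp$.
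\end{proof}

Now let $\lambda$ satisfy \eqref{region} and let $r=(\cA-\lambda)V_a$. By Lemma \ref{L:resolvent} and the Lax--Milgram theorem, there is a unique $u\in\cV_0$ such that $\xi=(\lambda+\cL)^{-1}(u+r)$ satisfies
\begin{equation}\label{aux}
\langle u,v\rangle+\omega(\xi,v)=0\qquad\text{for all }v\in\cV_0 .
\end{equation}
It is linear in $a$ and holomorphic in $\lambda$. Equation \eqref{aux} can be written as
\[
\mathcal B_\lambda(u+r^\sharp,v)=\langle r^\sharp,v\rangle-\omega\big((\lambda+\cL)^{-1}\Pi^\perp(r-r^\sharp),v\big).
\]
Lemmas \ref{L:resolvent} and \ref{L:residual} therefore give
\begin{equation}\label{ubound}
\|u\|+\|\Pi^\perp\xi_\perp\|\lesssim\eps[a].
\end{equation}

We have $u=\PP(\xi\times\bO)$ if \eqref{aux} also holds for the fields $v=\PP(V_{a'}\times\bO)$, which are orthogonal to $u$. Write such a field as $r'+(\cL-\bar\lambda)V_{a'}$, with $r'=(\cA+\bar\lambda)V_{a'}$. Since $u\in\cV_0$,
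\[
\omega\big(\xi,(\cL-\bar\lambda)V_{a'}\big)=-\omega(u+r,V_{a'})=-\omega(r,V_{a'}).
\]
So the remaining equations are
\[
\mathcal D_\lambda(a,a'):=\omega(r,V_{a'})-\omega(\xi,r')=0\qquad\text{for all }a'.
\]
Suppose they hold for some $a\ne0$. Then the displacement $V_a+\xi$ satisfies the hypotheses of Lemma \ref{L:mode}, with $v=\PP(V_a\times\bO)+u$. This field is nonzero, because its two terms are orthogonal and the first equals $-V_a\cdot\nabla U+\tO(\eps|a|)$ on $\cT$.

Finally, apply Lemma \ref{L:residual} to $r'$, with $-\bar\lambda$ in place of $\lambda$. By \eqref{aux} and \eqref{ubound},
\[
\omega(\xi,r')=\omega\big(\Pi^\perp\xi,r'-r'^\sharp\big)-\langle u,r'^\sharp\rangle=\tO\big(\eps^2[a][a']\big).
\]
We have obtained the following reduction.

\begin{theorem}\label{T:reduce}
In the region \eqref{region} there is a sesquilinear form $\mathcal D_\lambda$ on $\mathbb C^2$, holomorphic in $\lambda$, such that
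\[
\mathcal D_\lambda(a,a')=\omega\big((\cA-\lambda)V_a,V_{a'}\big)+\tO\big(\eps^2[a][a']\big).
\]
If $\mathcal D_\lambda$ is degenerate, then $\lambda$ is an eigenvalue at $\beta$.
\end{theorem}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

It remains to identify the main term of $\mathcal D_\lambda$ with the filament matrix. Both come from second variations of an energy. We compare the energies to lowest order for complex displacements, and then use Cauchy's inequalities.

\begin{lemma}\label{L:compare}
For all $a,a'$ we have $\omega(\cA V_a,V_{a'})=\omega(V_{Ma},V_{a'})+\tO\big(\eps^{1/2}[a][a']\big)$.
\end{lemma}

\begin{proof}
Both forms are Hermitian, the second by \eqref{M} and \eqref{omegaV}. By polarization we may take $a'=a$.

\emph{Step 1: the energies.} Let $V=\re V_a$. In the first three steps we also allow $k=0$. Put
\[
X_z=X+zV(s),\qquad\bd_z=\bd+z\big(V(s+\sigma)-V(s)\big),
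\]
and let $\bd_z^0$ be the value of $\bd_z$ at $y=y'=0$. By \eqref{chord} and \eqref{V}, there is $z_0$ with $z_0^{-1}\lesssim[a]$ such that $|\bd_z-\bd|\le|\bd|/10$ and $|zV'|\le1/10$ for complex $|z|\le z_0$. Lengths are continued analytically as $(x\cdot x)^{1/2}$, so that everything below is holomorphic on this disc. Define
\[
\mathsf E^\Sigma(z)=\frac12\avg\iint\varpi(y)\varpi(y')\int_{-\Sigma}^\Sigma\partial_sX_z(y,s)\cdot\partial_sX_z(y',s+\sigma)\,G(\bd_z)\,d\sigma\,dy\,dy' .
\]
The integrand is periodic in $s$, and $\avg$ is the average over a period. Let $\mathsf E_f^\Sigma$ be the same expression with $G_\mu(\bd_z^0)$ in place of $G(\bd_z)$. Since $\partial_sX_z$ is affine in $y$ and $\int y\varpi\,dy=0$, this is the truncated energy of the filament $\gamma+zV$.

Write $x=X_z(y,s)$ and $x'=X_z(y',s')$. The derivative of $x_s\cdot x'_{s'}\,G(x-x')$ with respect to $z$, taken through $x$, is
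\[
V\cdot\big[x_s\times(\nabla G\times x'_{s'})\big]+\partial_s\big[V\cdot x'_{s'}\,G\big].
\]
The derivative through $x'$ is symmetric to this. After averaging, the total derivatives leave only boundary terms at $\sigma=\pm\Sigma$, which tend to zero. As $\Sigma\to\infty$ we thus have, uniformly in $z$,
\[
\partial_z\mathsf E^\Sigma\to F(z):=\avg\int\varpi\,V\cdot(\partial_sX_z\times u_z)\,dy .
\]
Here $u_z$ is the Biot--Savart velocity of the displaced vortex at the displaced point $X_z$. Likewise $\partial_z\mathsf E_f^\Sigma\to F_f(z):=\Gamma\avg V\cdot\big((\bt+zV')\times u^f_z\big)$, where $u_z^f$ is the right side of \eqref{RM} for $\gamma+zV$.

\emph{Step 2: their difference.} For $|\sigma|\ge\eps^{-1/2}$ we have $G(\bd_z)-G_\mu(\bd_z^0)=\tO(\sigma^{-2})$. This region contributes $\tO(\eps^{1/2})$ to $\mathsf E^\Sigma-\mathsf E_f^\Sigma$. For $|\sigma|\le\eps^{-1/2}$, put $\tau=\bt(s)+zV'(s)$. By \eqref{taylor} and \eqref{V} we may replace $\partial_sX_z$, $\bd_z$, $\bd_z^0$ by $\tau$, $\eta+\sigma\tau$, $\sigma\tau$, with relative errors $\tO(\eps^{1/2})$. Now
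\[
\frac{|\tau|^2}2\int_\R\big(G(\eta+\sigma\tau)-G_\mu(\sigma\tau)\big)d\sigma=\frac{|\tau|}{4\pi}\log\frac\mu{|\eta_\tau|},\qquad|\eta_\tau|^2=|\eta|^2-\frac{(\eta\cdot\tau)^2}{|\tau|^2}.
\]
So for $|z|\le z_0$ and all $\Sigma\ge\eps^{-1/2}$,
\begin{equation}\label{Ediff}
\mathsf E^\Sigma-\mathsf E_f^\Sigma=\avg\frac{|\tau|}{4\pi}\iint\Omega_*(y)\Omega_*(y')\log\frac\mu{|\eta_\tau|}\,dy\,dy'+\tO(\eps^{1/2}).
\end{equation}
Let $m^2=|V'|^2-(\bt\cdot V')^2$. The direction of $\eta$ is uniformly distributed, because $\Omega_*$ is radial. By \eqref{mu}, the expression being averaged is, to second order in $z$,
\[
\frac{\Gamma_*^2}{4\pi}\Big(1+z\,\bt\cdot V'+\frac{z^2m^2}2\Big)\Big(-\frac12+\frac{z^2m^2}4\Big)=-\frac{\Gamma_*^2}{8\pi}\big(1+z\,\bt\cdot V'\big)+O(z^3).
\]
The cancellation of the quadratic term is the reason for the choice \eqref{mu}. Applying Cauchy's inequalities to the error in \eqref{Ediff} and letting $\Sigma\to\infty$, we obtain
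\begin{equation}\label{Fdiff}
(F-F_f)(0)=-\frac{\Gamma_*^2}{8\pi}\avg\bt\cdot V'+\tO(\eps^{1/2}[a]),\qquad(F-F_f)'(0)=\tO(\eps^{1/2}[a]^2).
\end{equation}

\emph{Step 3: the speeds.} Take $k=0$ and $V=e_r$, so that $\bt\cdot V'=\kappa$. We have $u_0=U+ce_3$ and $e_r\cdot(Z\times U)=(1-\kappa y_1)U^2$. By \eqref{moments},
\[
F(0)=\frac{\Gamma c}{\sqrt{1+h^2}}-\frac{\kappa\Gamma_*^2}{8\pi}+\tO(\eps^2),\qquad F_f(0)=\frac{\Gamma c_f}{\sqrt{1+h^2}} .
\]
The first relation in \eqref{Fdiff} gives $c-c_f=\tO(\eps^{3/2})$.

\emph{Step 4: the second variations.} Let $k>0$. The displaced vorticity has $z$-derivative $\curl(V\times\bO)$ at $z=0$. Hence
\[
\partial_zu_z\big|_{z=0}=\PP(V\times\bO)+V\cdot\nabla U=\cA V+U^sV' .
\]
Since $u_0=ce_3+U^sZ+U^1\bn+U^2\bb$, the two terms containing $U^s$ cancel in $F'(0)$. The terms containing $U^1$ and $U^2$ vanish by \eqref{moments}. Thus
\[
F'(0)=\tfrac12\,\omega(\cA V_a,V_a)+\Gamma c\avg V\cdot(V'\times e_3).
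\]
The same calculation for the filament gives
\[
F_f'(0)=\tfrac12\,\omega(V_{Ma},V_a)+\Gamma c_f\avg V\cdot(V'\times e_3).
\]
As $\avg V\cdot(V'\times e_3)=\frac\eps2|a_2|^2$, the lemma follows from Step 3 and \eqref{Fdiff}.
\end{proof}

We can now prove Theorem \ref{T:main}. Write $\lambda=\frac{\Gamma\beta}{4\pi R^2}\hat\lambda$, and let $\hat\lambda$ range over the closed disc of radius $R^{-1/3}$ centered at $(\sqrt{PQ}-iW)/\beta$. If $C_0$ is large, then \eqref{PQW} shows that \eqref{region} holds near this disc. By Theorem \ref{T:reduce}, Lemma \ref{L:compare} and \eqref{omegaV},
\[
\mathcal D_\lambda(a,a')=\omega\big(V_{(M-\lambda+K)a},V_{a'}\big),
\]
where the matrix $K$ is holomorphic in $\lambda$ and
\[
K_{11},K_{22}=\tO(\eps^{5/2}\beta),\qquad K_{12}=\tO(\eps^{5/2}),\qquad K_{21}=\tO(\eps^{5/2}\beta^2).
\]
The matrix $M$ is nilpotent at $\beta=0$. As in \cite{JP}, we remove this degeneracy by conjugating with $S=\mathrm{diag}(\beta,1)$, which replaces the phase by the local pitch:
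\[
-\frac{4\pi R^2}{\Gamma\beta}\,S(M-\lambda+K)S^{-1}=\begin{pmatrix}\hat\lambda+iW/\beta&Q\\P/\beta^2&\hat\lambda+iW/\beta\end{pmatrix}+\tO(\eps^{1/2}).
\]
By \eqref{PQW}, the determinant is $(\hat\lambda+iW/\beta)^2-PQ/\beta^2+O(R^{-2/5})$. The quadratic polynomial has exactly one zero in the disc, and its modulus on the boundary is at least $R^{-1/3}$. By Rouch\'e's theorem the determinant vanishes in the disc, and Theorem \ref{T:reduce} completes the proof.\qed

\section{Analysis for Fixed and for Small Pitch}\label{S:regimes}

We now evaluate $P$, $Q$ and $W$ for bounded $\beta$. Let $L=(1+h^2)^{-3/2}\log R$. On $|\vt|\le\pi$ we have $q=(1+h^2)\vt^2+(\mu/R)^2+O(\vt^4)$, and $q$ is comparable to $\vt^2+R^{-2}$. Therefore
\[
\int_{-\pi}^\pi\frac{\vt^2}{2q^{3/2}}\,d\vt=L+O(1),\qquad\int_{-\pi}^\pi\frac{R^{-2}\vt^2}{q^{5/2}}\,d\vt=O(1).
\]
Expanding the numerators, we see that this interval contributes to $P$, $Q$ and $W$, respectively,
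\begin{equation}\label{local}
\beta^2\big(L+O(1)\big),\qquad\big(1-(1+h^2)\beta^2\big)L+O(1),\qquad\beta\big(hL+O(1)\big),
\end{equation}
uniformly for $h\le h_0$. For fixed $h$, the proof of \eqref{PQW} shows that the region $|\vt|>\pi$ contributes $O(\beta^2)$, $O(1)$ and $O(\beta)$. Theorem \ref{T:main} thus gives the following result.

\begin{theorem}\label{T:fixed}
Fix $h>0$ and a core profile. There is $C$ such that, for all large $R$ and all $\beta$ with
\[
\beta>0,\qquad(1+h^2)\beta^2\le1-\frac C{\log R},
\]
the vortex $U$ has an eigenvalue at $\beta$ with positive real part. Uniformly in $\beta$, it satisfies
\[
\lambda=\frac{\Gamma\log R}{4\pi R^2(1+h^2)^{3/2}}\;\beta\left(\sqrt{1-(1+h^2)\beta^2}-ih+O\big((\log R)^{-1/2}\big)\right).
\]
\end{theorem}

The limiting band $(1+h^2)\beta^2<1$ is Betchov's condition $k<\kappa$. For small $\beta$ we recover the unstable branch of the Whitham prediction \eqref{whitham}.

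When the pitch is small, neighboring turns compete with local induction. Fix $\beta>0$ and suppose that
\begin{equation}\label{small}
R\to\infty,\qquad R^{-\alpha}\le h\to0,\qquad h^2\log R\to\chi\in[0,\infty).
\end{equation}
The region $|\vt|>\pi$ contributes only $O(h^{-1})$ to $h^2J$. On the interval $|\vt-2\pi n|\le\pi$, $n\ne0$, substitute $\vt=2\pi n+hx$. The other integrands in $P$ and $Q$ are $O(q^{-3/2})$. Moreover $q/h^2\ge C^{-1}(x^2+n^2)$, and $q/h^2\to x^2+d^2$ with $d=2\pi n$. The limiting integrals for $P$ and for $Q$ are $1-\cos2\pi n\beta$ times
\[
\int_\R\frac{dx}{(x^2+d^2)^{3/2}}\qquad\text{and}\qquad\int_\R\frac{2d^2-x^2}{(x^2+d^2)^{5/2}}\,dx,
\]
and both of these equal $2/d^2$. Writing $\{\beta\}$ for the fractional part, we have
\[
\mathsf b(\beta):=\sum_{n\ne0}\frac{1-\cos2\pi n\beta}{2\pi^2n^2}=\{\beta\}(1-\{\beta\}).
\]
By dominated convergence and \eqref{local}, $h^2P\to\mathsf b+\chi\beta^2$ and $h^2Q\to\mathsf b+\chi(1-\beta^2)$. Theorem \ref{T:main} now yields the pairing instability.

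\begin{theorem}\label{T:pair}
Assume \eqref{small}, and let $\ell=2\pi hR$ be the distance between turns. If $\mathsf b(\beta)+\chi(1-\beta^2)>0$, then for large $R$ the vortex $U$ has an eigenvalue at $\beta$ with
\[
\re\lambda=\frac{\pi\Gamma}{\ell^2}\Big(\sqrt{\big(\mathsf b(\beta)+\chi\beta^2\big)\big(\mathsf b(\beta)+\chi(1-\beta^2)\big)}+o(1)\Big).
\]
\end{theorem}

The wave numbers $\beta=\frac32,\frac52,\dots$ lie outside Betchov's band, but they are unstable as long as $\chi(\beta^2-1)<\frac14$. At these wave numbers adjacent turns move in opposite directions. These are the mutual-inductance modes of \cite{Wi}, observed in \cite{QBL}.

We finish with the nonlinear problem. The argument is Grenier's \cite{Gr}; see \cite{AO} for the corresponding result for vortex columns.

\begin{corollary}\label{C:nonlinear}
Fix $h>0$ and an integer $n>\sqrt{1+h^2}$, let $R$ be large, and let $\mathbb M=\R^2\times(\R/2\pi nhR\,\mathbb Z)$. There is $\delta_0>0$ such that, for every $m$ and every $\delta>0$, some smooth solution of \eqref{euler} on $\mathbb M\times[0,T]$ satisfies
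\[
\|\mathbf u(0)-U\|_{H^m(\mathbb M)}\le\delta,\qquad\inf_{b\in\R^3}\|\mathbf u(T)-U(\cdot+b)\|_{L^2(\mathbb M)}\ge\delta_0 .
\]
\end{corollary}

\begin{proof}
For $j\in\mathbb Z$ and $m\ge1$, let $\mathcal X_j^m$ consist of the divergence free Bloch fields in $H^m(\mathbb M)$ with $\beta=j/n$ and with vorticity supported in $\cT$. By the Fourier transform, $\curl$ identifies $\mathcal X_j^m$ with the divergence free $H^{m-1}$ Bloch fields that are supported in $\cT$ and have zero integral. On this space the linearized equation is generated by $-\cL$, whose group grows polynomially, plus the right side of \eqref{vort}, which is compact.

A compact perturbation of the generator does not change the essential growth bound, and any faster growth is due to eigenvalues \cite[Section IV.2]{EN}. Let $\sigma_*$ be the supremum, over all $j$, of the real parts of the unstable eigenvalues. It is positive by Theorem \ref{T:fixed}, and at most $\|\nabla U\|_\infty$ by the energy identity. It does not depend on $m$, because unstable eigenfunctions are smooth. So the growth bound on every $\mathcal X_j^m$ is at most $\sigma_*$.

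Choose an eigenpair $(\lambda,v)$ with $2\re\lambda>\sigma_*$, normalized so that $\re v\ne0$, and put $v_1=\re(e^{\lambda t}v)$. For $l\ge2$, let $v_l$ solve the linearized equation with zero data, forced by the divergence free part of $\sum_{i=1}^{l-1}v_i\times\curl v_{l-i}$. This forcing lies in a finite sum of the spaces $\mathcal X_j^m$. By induction, $\|v_l(t)\|_{H^m}\le C_{l,m}e^{lt\re\lambda}$.

Let $\mathbf u$ be the solution with data $U+\delta v_1(0)$, and write $\mathbf u=U+\sum_{l\le N}\delta^lv_l+\mathcal R$ and $\Theta=\delta e^{t\re\lambda}$. While $\|\mathcal R\|_{H^3}\le1$ and $\Theta$ is small, the $H^3$ energy estimate gives
\[
\frac d{dt}\|\mathcal R\|_{H^3}\le C\|\mathcal R\|_{H^3}+C_N\Theta^{N+1},
\]
with $C$ independent of $N$. Fix $N$ with $(N+1)\re\lambda>C$. The solution then exists until the time $T$ at which $\Theta$ reaches a small value $\Theta_0$ independent of $\delta$, and
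\[
\mathbf u(T)=U+\Theta_0\re(e^{iT\im\lambda}v)+O(\Theta_0^2)\quad\text{in }L^2(\mathbb M).
\]
A translate within distance $O(\Theta_0)$ of $U$ has $b=O(\Theta_0)$ modulo the period of $U$, and so equals $U+b\cdot\nabla U+O(\Theta_0^2)$. The fields $b\cdot\nabla U$ lie in the kernel of the linearized operator. Since $\re\lambda\ne0$, they stay a fixed distance from $\re(e^{iT\im\lambda}v)$. Taking $\Theta_0$ small and rescaling $\delta$ proves the claim.
\end{proof}

\begin{remark}
We have not shown that the eigenvalues of Theorem \ref{T:main} are the only unstable ones. Short-wave instabilities of the core are also expected, and the mode selected in the proof of Corollary \ref{C:nonlinear} may be one of them. We also leave open the marginal range $0<PQ<C_0\beta^2$, where the axial shear inside the core is comparable to the growth rate, and wakes made of several interlaced helices.
\end{remark}

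\end{document}
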